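\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Question}
\newtheorem{coro}[thm]{Corollary}
\def\C{\mathbb{C}}
\def\E{\mathbb{E}}
\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\T{\mathbb{T}}
\def\Z{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cM{\mathcal{M}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\cZ{\mathcal{Z}}
\def\fg{\mathfrak{g}}
\def\fh{\mathfrak{h}}
\def\fk{\mathfrak{k}}
\def\fl{\mathfrak{l}}
\def\fn{\mathfrak{n}}
\def\ns{{}^{*}}
\def\st{{}^{\circ}}
\def\e{\epsilon}
\def\ve{\varepsilon}

\title[Higher order Fourier analysis along analytic manifolds]{Higher order Fourier analysis along analytic manifolds: the unavoidable patterns in sets of positive density}
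\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Higher order Fourier analysis along spheres was developed to find spherical configurations in dense sets. In this paper we replace the rotations of one configuration by an arbitrary real analytic family $(v_1(t),\dots,v_k(t))$ of configurations in $\R^d$.

Under a non-degeneracy condition, we show that every set of positive upper Banach density contains a member of the family at every large scale if and only if there is no identity $\sum_jP_j(x+v_j(t))=1$ with homogeneous polynomials $P_j$ of the same positive degree. No symmetry and no lower bound on $d$ are assumed. For algebraic families, the condition only asks that no difference $v_j-v_i$ lies in an affine hyperplane, and on the real line it can be dropped. We also show that the non-degenerate families are exactly those controlled by a Gowers norm.
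\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Geometric Ramsey theory for analytic patterns}
In the series \cite{SunA,SunB,SunC,SunD}, Sun proved that dense subsets of $\mathbb{F}_p^d$ contain congruent copies of a given spherical configuration when $d$ and $p$ are large, extending \cite{LMP}. The linearization theorem of \cite{SunB} is a main ingredient of his inverse theorem on spheres. That work is the finite field model of a Euclidean question: \emph{which geometric patterns occur at every large scale in every subset of $\R^d$ of positive density?} The purpose of this paper is to answer this question for all non-degenerate analytic patterns.

\begin{defn}[Patterns]
Let $Q:=[0,1]^n$ and $k\geq2$. A \emph{pattern} in $\R^d$ is a tuple $v=(v_1,\dots,v_k)$ of maps $Q\to\R^d$ which are real analytic on a neighborhood of $Q$. Denote $v_{ij}:=v_j-v_i$. A \emph{copy of $v$ of size $\lambda$} is a set $\{x+\lambda v_j(t)\colon 1\leq j\leq k\}$ with $x\in\R^d$ and $t\in Q$.
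\begin{enumerate}[(i)]
\item We say that $v$ is \emph{unavoidable} if every measurable $E\subseteq\R^d$ with
$$\delta^*(E):=\limsup_{N\to\infty}\sup_{y\in\R^d}N^{-d}\,\vert E\cap(y+[0,N]^d)\vert>0$$
contains a copy of $v$ of every sufficiently large size.
\item We say that $v$ is \emph{obstructed} if there exist $a\geq1$ and real homogeneous polynomials $P_1,\dots,P_k$ of degree $a$ (some may be zero) such that
\begin{equation}\label{e:obs}
\sum_{j=1}^kP_j(x+v_j(t))=1\quad\text{for all }x\in\R^d,\ t\in Q.
\end{equation}
\item We say that $v$ is \emph{non-degenerate} if, for every $\xi\in\C^d\setminus\{0\}$, the functions $e^{\xi\cdot v_1},\dots,e^{\xi\cdot v_k}$ on $Q$ are linearly independent over $\C$.
\end{enumerate}
\end{defn}

Non-degeneracy clearly implies that
\begin{equation}\label{e:hyp}
\text{for $i\neq j$, the set $v_{ij}(Q)$ lies in no affine hyperplane of $\R^d$.}
\end{equation}
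The converse holds when $v$ is \emph{algebraic}, meaning that its coordinates are algebraic functions of $t$ (Lemma \ref{l:alg}). The following is our main result.

\begin{thm}[Classification of unavoidable patterns]\label{t:main}
A non-degenerate pattern $v$ is unavoidable if and only if it is not obstructed. In that case, if $\delta^*(E)\geq\delta>0$, then for all sufficiently large $\lambda$,
\begin{equation}\label{e:count}
\limsup_{N\to\infty}\sup_{y\in\R^d}N^{-d}\int_{y+[0,N]^d}\int_Q\prod_{j=1}^k1_E(x+\lambda v_j(t))\,dt\,dx\geq c,
\end{equation}
where $c>0$ depends only on $\delta$ and $k$.
\end{thm}

By analytic continuation, the classification also applies to families parametrized by a connected analytic manifold: one restricts to any coordinate cube.

Earlier results concern particular families. For the rotations of a fixed configuration, the case of two points was settled in \cite{FKW,FM} and that of simplices by Bourgain \cite{Bou}. Bourgain and Graham \cite{Gra} found the quadratic obstruction for non-spherical configurations, and our proof of necessity is their construction. Lyall and Magyar treated a class of distance graphs and products of simplices \cite{LM1,LM2}. Ziegler \cite{Zie} showed that the obstruction disappears if $E$ is replaced by a neighborhood of $E$. The closest work is that of Magyar and Sun \cite{MS}, who recently proved that every spherical configuration is unavoidable in sufficiently high dimension. Without rotation invariance, Cook, Magyar and Pramanik \cite{CMP} treated three-term progressions with prescribed $\ell^p$ gap in high dimension, and asked about general norms. Durcik and Kova\v{c} \cite{DK} posed the problem for longer progressions.

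The main analytic input for Theorem \ref{t:main} is the next result.

\begin{thm}[Patterns controlled by Gowers norms]\label{t:gowers}
A pattern $v$ is non-degenerate if and only if there exists $s\in\N$ with the following property. For every $\delta>0$ there exists $\eta>0$ such that for all $1\leq i\leq k$ and all measurable $f_1,\dots,f_k\colon\R^d\to\C$ bounded by $1$, with $f_i$ supported in $[0,1]^d$,
$$\Bigl\vert\int_{\R^d}\int_Q\prod_{j=1}^kf_j(x+v_j(t))\,dt\,dx\Bigr\vert\geq\delta\quad\Longrightarrow\quad\Vert f_i\Vert_{U^s}\geq\eta.$$
\end{thm}

The usual way to such an estimate is repeated use of the Cauchy--Schwarz inequality. For a general analytic $v$ this process does not terminate, since differences of $v$ are no simpler than $v$. Trilinear forms along curved foliations were studied in \cite{JMR,Chr}. Here $k$ is arbitrary, and polynomial phases of high degree may resonate.

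We record three consequences of Theorem \ref{t:main}.

\begin{coro}[Algebraic patterns]\label{c:alg}
An algebraic pattern satisfying (\ref{e:hyp}) is unavoidable if and only if it is not obstructed. When $d=1$, this holds for every algebraic pattern.
\end{coro}

\begin{coro}[Symmetric patterns]\label{c:sym}
Let $v$ be a non-degenerate family parametrized by a connected analytic manifold $M$. If $v_1,\dots,v_k$ have the same distribution under some compactly supported probability measure on $M$, then $v$ is unavoidable.
\end{coro}

The second hypothesis holds whenever the family is invariant under a transitive group of permutations of the $k$ points. The Poncelet $k$-gons between two nested ellipses are an example. Taking $M=SO(d)$ with Haar measure gives the unavoidability of spherical configurations proved in \cite{MS}, in every $\R^d$ with $d\geq2$ that contains the configuration.

\begin{coro}[Progressions with gap on a hypersurface]\label{c:ap}
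Let $\Sigma\subseteq\R^d$ be a connected, analytic and semialgebraic hypersurface lying in no affine hyperplane. The family $(0,u,\dots,(k-1)u)$, $u\in\Sigma$, is unavoidable if and only if no homogeneous polynomial of degree between $1$ and $k-1$ is identically $1$ on $\Sigma$.
\end{coro}

\begin{rem}
Our proofs give no explicit bound for $\eta$. They do not cover degenerate patterns, such as boxes with edges in prescribed subspaces \cite{LM2}. They use the small scales of $\R^d$ and so do not transfer to $\mathbb{F}_p^d$.
\end{rem}

\subsection{Organization and notation}
In Section \ref{s:fac} we attach a factor to each infinitesimal scale and outline the proof. Section \ref{s:equi} contains an equidistribution theorem. Theorem \ref{t:gowers} is proved in Sections \ref{s:deg}--\ref{s:mart}, and Theorem \ref{t:main} and its corollaries in Section \ref{s:main}. Section \ref{s:open} lists open questions. The two deep results that we quote are the multidimensional Szemer\'edi theorem \cite{FK} and the inverse theorem for the Gowers norms \cite{GTZ}; see Appendix \ref{s:app} for the latter.

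We use the following notation.
\begin{itemize}
\item $B:=[0,1]^d$, $\T:=\R/\Z$, and $v_{ij}'$ is the Jacobian matrix of $v_{ij}$.
\item $\Delta_ha(z):=a(z+h)\overline{a(z)}$ and $\Vert a\Vert_{U^s}^{2^s}:=\int\Delta_{h_1}\cdots\Delta_{h_s}a(z)\,dz\,dh_1\cdots dh_s$.
\item Nilpotent Lie groups are connected and simply connected, and their subgroups, other than lattices, are connected. The \emph{coordinates} of $g\in G$ are those of $\log g\in\fg$. The lower central series is $\fg=\fg^{(1)}\supseteq\fg^{(2)}\supseteq\cdots$.
\item A nilmanifold $G/\Gamma$ carries its Haar probability measure. A subgroup $H$ is \emph{rational} if $H\cap\Gamma$ is a lattice in $H$. A \emph{rational character} is a continuous homomorphism $G\to\R$ mapping $\Gamma$ into $\Z$. Every proper rational subgroup lies in the kernel of a nontrivial rational character.
\end{itemize}
Unless stated otherwise, $v$ is a fixed non-degenerate pattern.

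\section{Nilfactors at infinitesimal scales}\label{s:fac}

\subsection{The limit setting}
As in \cite{GTZ,Sze}, we work in an ultrapower, and we use transfer, overspill and countable saturation. A hyperreal $a$ is \emph{limited}, written $a=O(1)$, if it is bounded by a standard real. Its standard part is $\st a$, and $a\approx b$ means that $a-b$ is infinitesimal. Polynomials have standard degree and hyperreal coefficients, unless they are called standard. A polynomial is \emph{limited} if its coefficients are.

The extension of a cube or torus carries the Loeb measure. Every bounded measurable function agrees almost everywhere with the standard part of a bounded internal function (a \emph{lift}). Internal measure preserving maps preserve the Loeb measure, the standard part map sends it to Lebesgue measure, and Fubini's theorem holds on internal products. See \cite{Cut} for these facts. We identify a bounded internal function with its standard part and omit stars from domains of integration.

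Let $X:=\ns\T^d$ and $\Omega:=X\times\ns Q$. For $u=(x,t)\in\Omega$ write $x_j:=x+v_j(t)$. For a tuple $f=(f_1,\dots,f_k)$ in $L^\infty(X)$, denote
$$\Lambda(f):=\int_\Omega\prod_jf_j(x_j)\,du,\qquad\cD_i(f)(y):=\int_Q\prod_{j\neq i}f_j(y+v_{ij}(t))\,dt.$$
Thus $\Lambda(f)=\int_Xf_i\,\cD_i(f)$. A \emph{factor} is a sub-$\sigma$-algebra $\cB$ of the Loeb $\sigma$-algebra which contains the null sets and is invariant under all translations of $X$. Testing against functions orthogonal to $\cB$ and integrating in $y$ first, we see that
\begin{equation}\label{e:dual}
\text{if the $f_j$, $j\neq i$, are $\cB$-measurable, then so is $\cD_i(f)$.}
\end{equation}
We write $\E(f\vert\cB)$ for the tuple of conditional expectations.

A \emph{scale} is a positive infinitesimal. For $f\in L^\infty(X)$ and hyperreal $r>0$, denote
$$f_{x,r}(z):=f(x+rz),\qquad\Vert f\Vert_{s,r}:=\int_X\Vert1_Bf_{x,r}\Vert_{U^s}\,dx.$$
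Using a lift of $f$, we see that $\Vert f\Vert_{s,r}$ is the standard part of an internal function of $r$.

\subsection{Functions which are locally nilsequences}

\begin{defn}[Nilsequences]
A \emph{nilsequence of order at most $s$} is a function $\phi(z)=F(z,g(z)\Gamma)$ of limited $z\in\ns\R^d$. Here $G/\Gamma$ is a standard nilmanifold of step at most $s$, $F$ is a standard bounded continuous function on $\R^d\times G/\Gamma$, and $\log g$ is a polynomial of degree at most $s$. For $s=\infty$ we allow any standard order.
\end{defn}

The nilsequences of order at most $s$ form an algebra. It is stable under composition with continuous functions, and under substitutions $z\mapsto\alpha z+\beta$ with $\alpha,\beta$ limited. We need the following form of the theorem of Green, Tao and Ziegler, derived in Appendix \ref{s:app}.

\begin{thm}[Inverse theorem and its converse]\label{t:gtz}
For each $s\in\N$ there exists $s^\sharp\geq2$ such that the following hold for every bounded measurable $a$ supported in $\ns B$.
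\begin{enumerate}[(i)]
\item If $a$ is orthogonal to all nilsequences, then $\Vert a\Vert_{U^s}=0$.
\item If $\Vert a\Vert_{U^{s^\sharp}}=0$, then $a$ is orthogonal to all nilsequences of order at most $s$.
\end{enumerate}
\end{thm}

\begin{defn}[Local nilfactors]
Let $r$ be a scale and $1\leq s\leq\infty$. Consider the $f\in L^\infty(X)$ such that, for almost every $x$ and all standard $R$, the function $f_{x,r}$ lies in the closure in $L^2(\ns[-R,R]^d)$ of the nilsequences of order at most $s$. They form a unital algebra, closed under conjugation, translation and bounded almost everywhere convergence. So they are the bounded functions measurable with respect to a factor, which we denote by $\cZ_s(r)$. We write $\cZ(r):=\cZ_\infty(r)$.
\end{defn}

Measurability is handled by the following remark. There are countably many nilmanifolds, and for approximation purposes $F$ may be taken from a countable dense set. Call the choice of $G/\Gamma$, such an $F$, and a degree a \emph{type}. For a fixed type and a lift of $f$, the distance from $f_{x,r}$ to the nilsequences of that type is an internal measurable function of $x$. A nearly optimal $g$ can be chosen internally and measurably, by taking the first one with hyperrational coefficients. The same applies to correlations.

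\begin{lem}\label{l:fac}
Let $r'\leq r$ be scales and $1\leq s\leq\infty$.
\begin{enumerate}[(i)]
\item We have $\cZ_s(2r)=\cZ_s(r)\subseteq\cZ_s(r')$.
\item We have $\E(f\vert\cZ_s(r))=0$ if and only if, for almost every $x$, the function $1_Bf_{x,r}$ is orthogonal to all nilsequences of order at most $s$.
\item If $\E(f\vert\cZ(r))=0$, then $\Vert f\Vert_{S,r}=0$ for all $S\in\N$.
\end{enumerate}
\end{lem}
\begin{proof}
The equality in Part (i) is clear. If $\phi$ is within $\e$ of $f_{x,r}$ in $L^2(\ns[-R-1,R+1]^d)$, then the squared distance on $\ns[-R,R]^d$ between $f_{x+ry,r'}$ and $\phi(y+(r'/r)\,\cdot)$ has mean at most $(2R)^d\e^2$ over $y\in\ns B$. Letting $\e\to0$ and integrating in $x$ gives the inclusion.

The ``if'' direction of Part (ii) follows from $\int_Xf\overline\psi=\int_X\int_Bf_{x,r}\overline{\psi_{x,r}}$. For the other direction, suppose that orthogonality fails on a set of positive measure. Then there exist a type, a standard $\eta>0$ and an internal set of $x$ of positive measure on which some $\phi_x$ of that type satisfies $\mathrm{Re}\int_Bf_{x,r}\overline{\phi_x}>\eta$ (for a lift of $f$). By averaging over $x_0$, this set contains a non-infinitesimal proportion of some grid $x_0+r\{0,\dots,\lfloor1/r\rfloor-1\}^d$. For these grid points $x$, set $\psi(x+rz):=\phi_x(z)$ for $z\in\ns[0,1)^d$, and set $\psi:=0$ elsewhere. Each cube of side $O(r)$ meets a limited number of cells, so $\psi$ is $\cZ_s(r)$-measurable. It correlates with $f$.

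Part (iii) follows from Part (ii) and Theorem \ref{t:gtz} (i).
\end{proof}

\subsection{Outline of the proof of Theorem \ref{t:main}}
Every function is $\cZ(r)$-measurable when $r$ is small enough. We let $r$ increase and show that $\Lambda(\E(f\vert\cZ(r)))$ does not change.

\textbf{Step 1.} On $\cZ(r)$, the form $\Lambda$ only sees $\cZ_s(r)$, where $s$ depends only on $v$ (Section \ref{s:deg}).

\textbf{Step 2.} Nilsequences of order at most $s$ satisfy a von Neumann inequality whose constants do not depend on the nilmanifold. By overspill, $\Lambda$ does not change where the chain $\cZ(r)$ jumps (Section \ref{s:neu}).

\textbf{Step 3.} The chain may also decrease continuously. There we expand $\Lambda$ to second order, as in It\^o's formula, and show that the second order terms are negligible. This gives Theorem \ref{t:gowers} (Section \ref{s:mart}).

\textbf{Step 4.} If $v$ is not obstructed, then the density of copies of size $\lambda$ converges as $\lambda\to\infty$. The limit is positive by the multidimensional Szemer\'edi theorem (Section \ref{s:main}).

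\section{Equidistribution along analytic maps}\label{s:equi}

The results of this section are analogues of the theorems of Green and Tao \cite{GT} for polynomial orbits, and of Kra, Shah and Sun \cite{KSS} for dilated analytic curves. We give proofs because we need arbitrary coefficients and infinitesimal domains.

\begin{lem}[Splitting]\label{l:split}
Let $\fl=\fl_1\supseteq\dots\supseteq\fl_{c+1}=0$ be a real Lie algebra, of any dimension, with $[\fl_i,\fl_j]\subseteq\fl_{i+j}$. Let $\pi$ be a linear projection preserving each $\fl_i$. For each $Y\in\fl$ there is a unique $U\in\fl$ with $\exp Y=\exp(\pi U)\exp(U-\pi U)$. It is a polynomial in $Y$ of degree at most $c$, without constant term.
\end{lem}
\begin{proof}
The equation reads $U=Y-\Theta(\pi U,U-\pi U)$, where $\Theta$ is the nonlinear part of the Baker--Campbell--Hausdorff formula. The right side modulo $\fl_{i+1}$ depends only on $U$ modulo $\fl_i$. So iteration gives a unique solution. Its terms of degree $m$ in $Y$ lie in $\fl_m$.
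\end{proof}

For a subgroup $H$ of $G$, choose a projection of $\fg$ with kernel $\fh$ which preserves each $\fg^{(i)}$. The lemma writes $g=\ve_H(g)h$ with $h\in H$, where $\ve_H(g)$ depends only on $gH$. We say that a map $g$ into $\ns G$ is \emph{limited modulo $H$} if $\ve_H\circ g$ is limited. Equivalently, each value of $g$ is a limited element times an element of $\ns H$.

\begin{defn}[Tame algebras]
Let $\square$ be a unit cube $[0,1]^m$. A $\ns\R$-algebra of internal smooth functions on $\ns\square$, closed under differentiation, is \emph{tame} if each nonzero element has the form $\Xi a_0$. Here $\Xi>0$ is hyperreal, and $a_0$ is infinitely close, with all its derivatives, to a nonzero standard analytic function on $\square$.
\end{defn}

The finite $\ns\R$-linear combinations of standard analytic functions on $\square$ form a tame algebra $\cA$: write an element using linearly independent functions, and divide by the largest coefficient. For a scale $r$ and $t\in\ns Q$, let $\cA_{t,r}$ be the algebra of functions
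\begin{equation}\label{e:A}
a(z,\tau)=\sum_ic_i\varphi_i(rz,t+r\tau),
\end{equation}
where the sum is finite, $c_i\in\ns\R$, and the $\varphi_i$ are standard and analytic near $\{0\}\times Q\subseteq\R^{d+n}$. It contains all polynomials.

\begin{lem}\label{l:tame}
Let $\cV$ be a finite dimensional space of such $\varphi_i$. There exists $m(\cV)\in\N$, independent of $t$ and $r$, such that each nonzero function (\ref{e:A}) with $\varphi_i\in\cV$ equals $\Xi a_0$, where $a_0$ is infinitely close, with all derivatives and at all limited points, to a nonzero standard polynomial of degree at most $m(\cV)$.

In particular $\cA_{t,r}$ is tame, and an element which is limited on the unit cube is limited, with all derivatives, at all limited points.
\end{lem}
\begin{proof}
Take the $\varphi_i$ to be a basis of $\cV$, and let $c:=\max\vert c_i\vert$. By analyticity and compactness, there is $m$ such that the $m$-jet is uniformly injective on $\cV$ at all points of $\{0\}\times Q$. So the largest coefficient $\Xi$ of the Taylor polynomial of $a$ of degree $m$ satisfies $cr^m=O(\Xi)$. The remainder and its derivatives are $O(cr^{m+1})$.
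\end{proof}

\begin{prop}[Equidistribution]\label{p:equi}
Let $g\colon\ns\square\to\ns G$ have coordinates in a tame algebra. Suppose that $\chi\circ g$ has unlimited oscillation for every nontrivial rational character $\chi$. Then for every standard continuous $F$,
$$\int_\square F(w,g(w)\Gamma)\,dw=\int_\square\int_{G/\Gamma}F(w,y)\,dy\,dw.$$
\end{prop}
\begin{proof}
The left side defines a probability measure $\nu$ on $\square\times G/\Gamma$. We induct on $\dim G$, noting that the hypothesis passes to quotients. Let $Z$ be the center of $G$. By Fourier expansion, we may assume that $F$ transforms under $Z$ by a character $\zeta$ of the torus $Z/(Z\cap\Gamma)$. If the kernel of $\zeta$ has positive dimension, then $F$ descends to a smaller nilmanifold. So we may assume that $\dim Z=1$ and $\zeta$ is nontrivial, and we must show that $\nu(F)=0$.

The induction hypothesis for $G/Z$ gives $\vert\nu(F)\vert\leq\nu(\vert F\vert)=\Vert F\Vert_1$ for all $F$ with character $\zeta$. Hence $\nu(F)=\langle F,\rho\rangle$ for these $F$, where $\rho\in L^2(\square\times G/\Gamma)$ has character $\zeta$.

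By the hypothesis, some logarithmic derivative $(\partial_ig)g^{-1}$ is unlimited. By tameness it is $\Xi$ times a map infinitely close to a nonzero standard analytic map $Y\colon\square\to\fg$, with $\Xi$ unlimited. Let $F$ be smooth and vanish near $\partial\square$. Dividing the identity $\int\partial_i[F(w,g(w)\Gamma)]\,dw=0$ by $\Xi$, we get $\nu(Y(w)F)=0$. It follows that, for almost every $w$, the function $\rho(w,\cdot)$ is fixed by $\exp(\R Y(w))$, and $Y(w)\neq0$.

We finish with Mautner's argument. Suppose that a vector in a unitary representation is fixed by $\exp(\R Y_1)$, where $Y_1$ is not central. Choose $U$ with $[Y_1,U]\neq0$, and let $m\geq1$ be maximal with $Y_2:=\mathrm{ad}_{Y_1}^mU/m!\neq0$. As $\theta\to\infty$,
$$\exp(b\theta^{-m}U)\to1,\qquad\exp(\theta Y_1)\exp(b\theta^{-m}U)\exp(-\theta Y_1)\to\exp(bY_2).$$
So the vector is fixed by $\exp(\R Y_2)$, and $Y_2$ lies deeper in the lower central series. After finitely many steps, $\rho(w,\cdot)$ is fixed by $Z$. Since $\zeta$ is nontrivial, $\rho=0$.
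\end{proof}

Now let $g$ be any map with coordinates in a tame algebra and $g(0)=1$. A \emph{hull} of $g$ is a minimal rational subgroup $H$ modulo which $g$ is limited. Write $g=\ve h$ with $\ve=\ve_H\circ g$. Then $h(0)=1$. If $\chi\circ h$ had limited oscillation for a nontrivial rational character $\chi$ of $H$, then $g$ would be limited modulo $\ker\chi$. So Proposition \ref{p:equi} applies to $h$, and
\begin{equation}\label{e:hull}
\int_\square F(w,g(w)\Gamma)\,dw=\int_\square\int_{H/(H\cap\Gamma)}F(w,\st\ve(w)y)\,dy\,dw.
\end{equation}

We call a nilsequence $F(z,g(z)\Gamma)$ \emph{reduced} if $g(0)=1$ and $G$ is a hull of $g$. Every nilsequence of order at most $s$ has a reduced form, of order bounded in terms of $s$. Indeed, write $g(0)=b\gamma$ with $b$ limited and $\gamma\in\ns\Gamma$, and factor $b^{-1}g\gamma^{-1}=\ve h$ as above. Then replace $g$ by $h$ and $F$ by $F(z,\st b\,\st\ve(z)y)$.

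\section{Lowering the order of local nilsequences}\label{s:deg}

Fix a scale $r$. For $u=(x,t)\in\Omega$ and $w=(z,\tau)$, denote
$$p_j(w):=z+\frac{v_j(t+r\tau)-v_j(t)}{r},\qquad\Lambda_u(f):=\int_{[0,1]^{d+n}}\prod_j(f_j)_{x_j,r}(p_j(w))\,dw.$$
An infinitesimal shift changes $\ns Q$ by a null set, so $\Lambda(f)=\int_\Omega\Lambda_u(f)\,du$. By (\ref{e:hyp}) and analyticity, for $i\neq j$ and any proper subspace $V$ of $\R^d$,
\begin{equation}\label{e:null}
\text{the set of $t$ with $\mathrm{im}\,v_{ij}'(\st t)\subseteq V$ is null.}
\end{equation}

\subsection{Approximate relations between polynomials}
The next lemma is the only place where we use more of non-degeneracy than (\ref{e:hyp}). Denote $b_{\beta,j}(t,\xi):=e^{-\xi\cdot v_j(t)}\partial_t^\beta e^{\xi\cdot v_j(t)}$, which is a polynomial in $\xi$.

\begin{lem}\label{l:null}
There exists $m\in\N$ such that, for every $i$ and every $\vert\alpha\vert=m$, we have
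\begin{equation}\label{e:ns}
\sum_\beta a_\beta(t,\xi)b_{\beta,j}(t,\xi)=1_{i=j}\,\xi^\alpha\qquad(1\leq j\leq k)
\end{equation}
for finitely many polynomials $a_\beta$ in $\xi$, whose coefficients are quotients of standard real analytic functions of $t$.
\end{lem}
\begin{proof}
Fix $t\in Q$. For $\xi\in\C^d\setminus\{0\}$, the vectors $(b_{\beta,j}(t,\xi))_j$ span $\C^k$. Otherwise a nontrivial combination of the $e^{\xi\cdot v_j}$ would vanish to infinite order at $t$. So the $k\times k$ minors have no common zero $\xi\neq0$. By the Nullstellensatz and Cramer's rule, (\ref{e:ns}) can be solved at this $t$ for some $m$.

Hence the same $m$, and the same bounds on $\vert\beta\vert$ and $\deg a_\beta$, work for a set of $t$ of positive measure. With these bounds, (\ref{e:ns}) is a finite linear system with real analytic coefficients. Its matrix and its augmented matrix have their generic ranks off a null set. These ranks are therefore equal, and the system is solvable over the field of quotients.
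\end{proof}

\begin{lem}\label{l:abel}
There exists $s_1\in\N$, depending only on $v$, with the following property. Let $P_{j,y}$, for $1\leq j\leq k$ and $y\in X$, be polynomials on $\ns\R^d$. Let $W\subseteq\Omega$ be a measurable set such that $\sum_jP_{j,x_j}(p_j(w))$ is limited on the unit cube for all $u\in W$. Then for almost every $u\in W$ and all $i$:
\begin{enumerate}[(i)]
\item the coefficients of $P_{i,x_i}$ of degree greater than $s_1$ are limited;
\item if at most two of the families $(P_{j,y})_y$ are nonzero, then all the coefficients of $P_{i,x_i}$ of positive degree are limited.
\end{enumerate}
\end{lem}
\begin{proof}
Let $W_0$ be the set of $u\in W$ for which no denominator in Lemma \ref{l:null} vanishes at $\st t$. Let $W_{l+1}$ be the set of $u\in W_l$ such that, for each $j$, the fiber $\{t'\colon(x_j-v_j(t'),t')\in W_l\}$ has positive measure. By Fubini's theorem, each $W_l$ has full measure in $W$. By Lemma \ref{l:tame}, for $u\in W$ and all limited $z,\tau$,
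\begin{equation}\label{e:rel}
P_{i,x_i}(z)=-\sum_{j\neq i}P_{j,x_j}(z+q_{ij}^t(\tau))+O(1),\qquad q_{ij}^t(\tau):=\frac{v_{ij}(t+r\tau)-v_{ij}(t)}r.
\end{equation}

We first prove Part (ii), with the two indices being $i$ and $j$. Let $u\in W_1$ and $P:=P_{i,x_i}$. For $t'$ in the fiber over $x_i$, compare (\ref{e:rel}) at $(z,\tau)$ and at $(z+q_{ij}^{t'}(\tau),0)$. This gives $P(z+q_{ij}^{t'}(\tau))-P(z)=O(1)$. If $P-P(0)$ is unlimited, divide it by its largest coefficient and take the standard part. The result is a nonconstant polynomial which is invariant under translation by $\mathrm{im}\,v_{ij}'(\st t')$. By (\ref{e:null}) these subspaces span $\R^d$, a contradiction.

For Part (i), we begin with a weaker bound. Let $u\in W_0$. By Lemma \ref{l:tame}, all derivatives of $\sum_jP_{j,x_j}(p_j(w))$ are limited. Applying $r^{-\vert\beta\vert}\partial_\tau^\beta$ to this function at $\tau=0$ gives $\sum_jb_{\beta,j}(t,r^{-1}\partial_z)P_{j,x_j}$. So (\ref{e:ns}) provides $C\in\N$, depending only on $v$, such that
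\begin{equation}\label{e:weak}
\text{$\partial^\alpha P_{j,x_j}$ has coefficients $O(r^{-C})$ for all $u\in W_0$, all $j$ and all $\vert\alpha\vert=m$.}
\end{equation}

To remove the loss $r^{-C}$, we iterate (\ref{e:rel}) along a tree. Let $u\in W_d$ and $P:=P_{i,x_i}$. Choose an element of $W_{d-1}$ whose $i$-th point is $x_i$, and expand $P$ by (\ref{e:rel}). Expand each of the $k-1$ new polynomials in the same way, using an element of $W_{d-2}$ and a new variable $\tau$, and so on. After $d$ rounds,
\begin{equation}\label{e:tree}
P(z)-(-1)^d\sum_{l=1}^LP_l(z+q_l(\boldsymbol\tau))=O(1),\qquad L:=(k-1)^d,
\end{equation}
where each $P_l$ satisfies (\ref{e:weak}) and each $q_l$ is a sum of $d$ maps $q_{i'j'}^{t'}$ in distinct variables. Each $t'$ is chosen from a set of positive measure. By (\ref{e:null}), we can arrange that along each branch the subspaces $\mathrm{im}\,v_{i'j'}'(\st t')$ enlarge their span until it is $\R^d$. Then the standard part of each $q_l'(0)$ is surjective.

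Fix a standard $b\in\R^d$ and choose limited $b_l$ with $q_l'(0)b_l=-b$. Let $\partial_l$ be the derivative in the direction $(b,b_l)$ of the variables $(z,\boldsymbol\tau)$. For $e\geq1$, the map $\partial_l^e(z+q_l(\boldsymbol\tau))$ and all its derivatives are $O(r^{\max(1,e-1)})=O(r^{e/2})$. By the chain rule and (\ref{e:weak}), the function $\partial_l^{2C}[(\partial^\alpha P_l)(z+q_l(\boldsymbol\tau))]$ and all its derivatives are limited.

Apply $\partial_z^\alpha\prod_l\partial_l^{2C}$ to (\ref{e:tree}). The result is limited by Lemma \ref{l:tame}, used on a power of $Q$. Hence $(b\cdot\nabla)^{2CL}\partial^\alpha P$ is limited for every standard $b$. By polarization, we may take $s_1:=m+2CL$.
\end{proof}

\subsection{The nilpotent case}

\begin{prop}[Order lowering]\label{p:deg}
There exists $s_0\in\N$, depending only on $v$, such that the following holds for every scale $r$. If $f_1,\dots,f_k\in L^\infty(\cZ(r))$ and $\E(f_i\vert\cZ_{s_0}(r))=0$ for some $i$, then $\Lambda(f)=0$.
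\end{prop}
\begin{proof}
We may assume that $i=1$ and $\vert f_j\vert\leq1$. Replacing $v_j$ by $v_{1j}$, we may also assume that $v_1=0$, so that $x_1=x$ and $p_1(w)=z$. Fix a standard $\e>0$. For each $j$ and almost every $y$, choose a reduced nilsequence $\phi_{j,y}(z)=F_{j,y}(z,g_{j,y}(z)\Gamma_{j,y})$, with $\vert F_{j,y}\vert\leq1$, within $\e$ of $(f_j)_{y,r}$ in $L^2$ of a standard cube containing the range of $p_j$. Denote
$$g_u(w):=(g_{j,x_j}(p_j(w)))_{1\leq j\leq k}.$$
This map has coordinates in $\cA_{t,r}$, and $g_u(0)=1$.

For an internal family of maps, being limited modulo a given rational subgroup is a countable union of internal conditions. There are countably many types and rational subgroups. So we can make our choices such that, up to a null set, $\Omega$ splits into countably many measurable sets $W$ on which the $k$ nilmanifolds $G_j/\Gamma_j$ and a hull $H\subseteq G:=\prod_jG_j$ of $g_u$ are constant. Fix such a $W$ of positive measure. It suffices to show that $\vert\Lambda_u(f)\vert\leq(k+1)\e$ for almost every $u\in W$.

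\textbf{Claim 1.} The group $H$ projects onto $G_i\times G_j$ for all $i\neq j$, and $\fg^{(k-1)}\subseteq\fh$.

If the projection is proper, then it is annihilated by a nontrivial rational character $\chi_i+\chi_j$. Thus $(\chi_i+\chi_j)\circ g_u$ is limited for $u\in W$. By Lemma \ref{l:abel} (ii), both $\chi_i\circ g_{i,x_i}$ and $\chi_j\circ g_{j,x_j}$ are limited for almost every $u\in W$. This is impossible for reduced nilsequences.

Now fix $j$ and elements $Y_i\in\fg_j$, $i\neq j$. Lift $Y_i$ to an element of $\fh$ whose $i$-th coordinate vanishes. The iterated bracket of these $k-1$ lifts lies in $\fg_j$ and equals that of the $Y_i$. This proves Claim 1.

Let $N_j:=H\cap G_j$. It is a rational normal subgroup of $G_j$, and $G_j/N_j$ has step at most $k$.

\textbf{Claim 2.} There exists $D$, depending only on $v$, such that for almost every $u\in W$ we have $g_{1,x}=bg'$, where $\log b$ is a limited polynomial and $\log g'$ has degree at most $D$ modulo the Lie algebra of $N_1$.

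For $1\leq i\leq k-1$, denote $\fn_j^i:=\fg_j\cap(\fh+\fg^{(i)})$ and $\fn^i:=\bigoplus_j\fn_j^i$. Then $\fn_j^1=\fg_j$, and $\fn_j^{k-1}$ is the Lie algebra of $N_j$. Since $\fh$ projects onto $\fg_j$, we have $[\fg_j,\fn_j^i]=[\fh,\fn_j^i]\subseteq\fn_j^{i+1}$. Also $\fh+\fn^i=\fh+\fg^{(i)}$.

Set $D_1:=0$ and $D_{i+1}:=k^2D_i+1+s_1$. We show by induction that, after multiplying each $g_{j,y}$ on the left by a limited polynomial map, $\log g_{j,x_j}$ has degree at most $D_i$ modulo $\fn_j^i$ for all $j$ and almost every $u\in W$. Such multiplications keep $g_u$ limited modulo $H$.

Suppose that this holds for some $i<k-1$. Pass to the quotient by $\fn^{i+1}$, keeping the same notation. Now $G$ has step at most $k$, the group $Z:=\exp\fn^i$ is central, and $\fh\cap\fg_j=0$. Let $\ell=\sum_j\ell_j$ be a linear form on $\fg$ which vanishes on $\fh$. Then $\ell\circ\log$ is a homomorphism on $HZ$ which is trivial on $H$. The map $\ve_{HZ}(g_u)^{-1}g_u$ takes values in $\ns(HZ)$ and is limited modulo $H$, so $\ell\circ\log$ is limited on it. In other words,
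\begin{equation}\label{e:Phi}
\sum_j\ell_j(\log g_{j,x_j}(p_j(w)))-\Phi(g_u(w))=O(1),
\end{equation}
where $\Phi(g):=\ell(\log g)-\ell(\log(\ve_{HZ}(g)^{-1}g))$.

The function $\Phi$ is invariant under $Z$ and is a polynomial of degree at most $k^2$ in $\log g$. So $\Phi(g_u(z,\tau))$ has degree at most $k^2D_i$ in $z$. Apply $\partial_z^\alpha$ with $\vert\alpha\vert=k^2D_i+1$ to (\ref{e:Phi}), using Lemma \ref{l:tame}, and then apply Lemma \ref{l:abel} (i). We find that, for almost every $u\in W$, the coefficients of $\ell_j(\log g_{j,x_j})$ of degree greater than $D_{i+1}$ are limited.

Since $\fh\cap\fg_j=0$, the form $\ell_j$ is arbitrary. So the part $P$ of $\log g_{j,x_j}$ of degree greater than $D_{i+1}$ is limited. It is central by the induction hypothesis, and it depends only on $j$ and $x_j$. Multiplying by $\exp(-P)$, lifted linearly to the original Lie algebra, removes it. This proves Claim 2, with $D:=D_{k-1}$.

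Let $s_0:=\max(k,D)$ and return to the original maps $g_{j,y}$. Fix a typical $u\in W$. Let $F'$ be the average of $F:=F_{1,x}$ over the $N_1$-orbits in $G_1/\Gamma_1$, and let $\phi'(z):=F'(z,g_{1,x}(z)\Gamma_1)$. By Claim 2, absorbing $\st b(z)$ into $F'$, we see that $\phi'$ has order at most $s_0$. By Lemma \ref{l:fac} (ii), it is orthogonal to $1_B(f_1)_{x,r}$. Hence Proposition \ref{p:equi} gives, with norms taken on $B\times G_1/\Gamma_1$,
$$\Vert F'\Vert_2^2=\langle F,F'\rangle=\int_B\phi_{1,x}\overline{\phi'}=\int_B(\phi_{1,x}-(f_1)_{x,r})\overline{\phi'}\leq\e\Vert F'\Vert_2.$$
Finally, compute $\int\prod_j\phi_{j,x_j}(p_j(w))\,dw$ by (\ref{e:hull}). Since $N_1$ is normal in $H$, we may average over its orbits first, which replaces $F$ by $F'$. Since $H$ projects onto $G_1$, the integral is at most $\Vert F'\Vert_1\leq\e$ in absolute value. It differs from $\Lambda_u(f)$ by at most $k\e$.
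\end{proof}

\section{A uniform von Neumann inequality}\label{s:neu}

\subsection{Polynomial skew products}
The first lemma is a standard statement, which we later transfer. Its proof is the PET induction of Bergelson \cite{Ber}, in the nilpotent form of Leibman \cite{Lei}.

\begin{lem}\label{l:pet}
For all $d,D,L$ there exist $S,C$ with the following property. Let $K/\Gamma_K$ be a nilmanifold of step at most $D$, and let $\mathcal{Y}:=\R^{n'}\times K/\Gamma_K$. For $1\leq l\leq L$ and $z\in\R^d$, let
$$T_l(z)(\tau,y):=(\tau+A_lz,\kappa_l(z,\tau)y),$$
where $A_l$ is linear and $\log\kappa_l$ is a polynomial of degree at most $D$. Let $\Psi_l\colon\mathcal{Y}\to\C$ be bounded by $1$, with support of measure at most $\mu$. Then for every bounded $a$ supported in $B$,
$$\Bigl\Vert\int a(z)\prod_{l=1}^L\Psi_l\circ T_l(z)\,dz\Bigr\Vert_{L^2(\mathcal{Y})}\leq C\mu^{1/2}\Vert a\Vert_{U^S}.$$
\end{lem}
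\begin{proof}
Let $\cP$ consist of the families $T(z)(\tau,y)=(\tau+Az+b,\kappa(z,\tau)y)$ with $\log\kappa\in\sum_i\fk^{(i)}\otimes\R[z,\tau]_{\leq iD}$. These transformations preserve the measure, and $\cP$ is a group under pointwise composition. Let $\cP_1:=\cP$ and $\cP_2:=\{A=0\}$. Continue the chain with the subgroups
$$\{A=0,\ b=0,\ \log\kappa\in\fk^{(i)},\ \deg(\log\kappa\bmod\fk^{(i+1)})\leq e\},$$
for $i=1,\dots,D$ and, for each $i$, for $e=iD,\dots,0$. End it with the trivial group. The length of the chain depends only on $D$. Each $\cP_{p+1}$ is normal in $\cP_p$, shifts in $z$ act trivially on $\cP_p/\cP_{p+1}$, and setting $z=0$ preserves each $\cP_p$. Hence, if $T\in\cP_p$ and $T(0)=\mathrm{id}$, then
\begin{equation}\label{e:shift}
T^h:=T(h)^{-1}T(\cdot+h)\equiv T\mod\cP_{p+1}.
\end{equation}

We prove the inequality for all $T_1,\dots,T_L\in\cP$. Absorbing $T_l(0)$ into $\Psi_l$, we assume that $T_l(0)=\mathrm{id}$. The \emph{level} of a nontrivial $T$ is the largest $p$ with $T\in\cP_p$. Let $w_p$ be the number of classes in $\cP_p/\cP_{p+1}$ represented by the $T_l$ of level $p$. We induct on the \emph{weight} $(w_1,w_2,\dots)$ in lexicographic order, for all $L$ simultaneously. Note that a given $L$ allows only finitely many weights.

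If all the $T_l$ are trivial, then the left side is at most $\mu^{1/2}\Vert a\Vert_{U^1}$. Otherwise discard the factors with trivial $T_l$, and assume that $T_L$ has the largest level. Expand the square of the norm, with variables $z+h$ and $z$, and compose with $T_L(z)^{-1}$. One factor becomes $\overline{\Psi_L}$, which is independent of $z$. By the Cauchy--Schwarz inequality, the square is at most $\mu^{1/2}$ times the integral over $h\in[-1,1]^d$ of a norm of the same kind. This norm is formed with $\Delta_ha$ and the $2L-1$ families $T_l^hT_L^{-1}$ $(l\leq L)$ and $T_lT_L^{-1}$ $(l<L)$.

By (\ref{e:shift}), the new weight agrees with the old one below the level of $T_L$, and is smaller by one at that level. We conclude by the induction hypothesis and the inequalities $\int\Vert\Delta_ha\Vert_{U^S}\,dh\ll\Vert a\Vert_{U^{S+1}}^2$ and $\Vert a\Vert_{U^S}\ll\Vert a\Vert_{U^{S+1}}$.
\end{proof}

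\begin{lem}[Uniform von Neumann inequality]\label{l:vn}
Let $s\in\N$, and let $V_1,\dots,V_L$ be standard analytic maps from $Q'=[0,1]^{n'}$ to $\R^d$. Let $Q''\subseteq Q'$ be a compact set on which all the $V_l'$ are surjective. There exist standard $S,C$ with the following property. Let $r$ be a scale, let $\st t\in Q''$, and let $q_l(\tau):=(V_l(t+r\tau)-V_l(t))/r$. Then
$$\Bigl\vert\int_B\int_{Q'}a(z)\prod_{l=1}^L\phi_l(z+q_l(\tau))\,d\tau\,dz\Bigr\vert\leq C\Vert a\Vert_{U^S}$$
for all bounded measurable $a$ supported in $\ns B$, and all nilsequences $\phi_l$ of order at most $s$ which are bounded by $1$.
\end{lem}
\begin{proof}
Let $\mathcal{N}$ be the $\sigma$-algebra on $\ns B$ generated by the nilsequences of order at most $s$. The left side is unchanged if $a$ is replaced by $a':=\E(a\vert\mathcal{N})$. In the integral defining $\Vert a'\Vert_{U^S}^{2^S}$, the shifted factors are $\mathcal{N}$-measurable, so the unshifted factor can be replaced by $a$. The Gowers--Cauchy--Schwarz inequality then gives $\Vert a'\Vert_{U^S}\leq\Vert a\Vert_{U^S}$. By approximation, we may assume that $a=1_B\phi_0$ for a nilsequence $\phi_0$ of order at most $s$.

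Write $\phi_l=F_l(z,g_l(z)\Gamma_l)$, $0\leq l\leq L$, in reduced form, with $\vert F_l\vert\leq1$ for $l\geq1$. Set $q_0:=0$. Let $H\subseteq\prod_lG_l$ be a hull of $g:=(g_l(z+q_l(\tau)))_l$, with lattice $\Gamma_H$, and let $\ve:=\ve_H\circ g$. The coordinates of $\ve$ are polynomials of bounded degree in $z$ and the $q_l(\tau)$. By Lemma \ref{l:tame}, $\st\ve$ is a polynomial map of bounded degree. Here and below, ``bounded'' refers to $s$ and the $V_l$ only.

The group $H$ projects onto $G_0\times G_l$ for $l\geq1$. Otherwise, a nontrivial rational character gives a relation $P_0(z)+P_l(z+q_l(\tau))=O(1)$ with $P_0(0)=P_l(0)=0$ and one of $P_0,P_l$ unlimited. Since $V_l'(\st t)$ is surjective, the argument for Lemma \ref{l:abel} (ii) shows that $P_0$ is limited. Then so is $P_l$, a contradiction.

Let $K$ be the kernel of $H\to G_0$, let $\Gamma_K:=K\cap\Gamma_H$, and let $\Gamma_0'\subseteq\Gamma_0$ be the image of $\Gamma_H$. Thus $K$ projects onto $G_l$ for $l\geq1$. Choose sections $\sigma\colon G_0\to H$ and $\sigma_l\colon G_l\to K$ which are linear in the coordinates. In (\ref{e:hull}) we may replace $\st\ve$ by $\tilde\ve:=\st\ve\,\sigma(\st\ve_0)^{-1}$, whose $0$-th component is trivial. For $h\in H$, denote
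$$\Upsilon(z,h):=\int_{Q'}\int_{K/\Gamma_K}\prod_{l=1}^LF_l\bigl(z+V_l'(\st t)\tau,\ \tilde\ve_l(z,\tau)h_ly_l\bigr)\,dy\,d\tau.$$
This is invariant under right multiplication of $h$ by $K$ and by $\Gamma_H$, so it is a standard continuous function on $B\times G_0/\Gamma_0'$. By (\ref{e:hull}), our integral equals $\int_B\int_{G_0/\Gamma_0'}F_0\Upsilon$. By Proposition \ref{p:equi}, applied to $g_0$ and the lattice $\Gamma_0'$, it also equals
\begin{equation}\label{e:ups}
\int_B\phi_0(z)\,\Upsilon(z,\sigma(g_0(z)))\,dz.
\end{equation}

Let $A_l$ be a right inverse of $V_l'(\st t)$, with norm bounded in terms of $Q''$. Define
$$\kappa_l(z,\tau):=\sigma_l\bigl(\tilde\ve_l(z,\tau)\,\sigma(g_0(z))_l\bigr),\qquad\Psi_l(\tau,y):=1_{Q'+A_lB}(\tau)\,F_l(V_l'(\st t)\tau,y_l).$$
Each $\log\kappa_l$ is a polynomial of bounded degree. With $T_l$ as in Lemma \ref{l:pet}, we have
$$\Upsilon(z,\sigma(g_0(z)))=\int_{\mathcal{Y}}1_{Q'}(\tau)\prod_{l=1}^L\Psi_l(T_l(z)(\tau,y))\,d\tau\,dy.$$
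So the transfer of Lemma \ref{l:pet} bounds (\ref{e:ups}) as required.
\end{proof}

\subsection{Jumps of the chain}
A \emph{cut} is a nonempty proper initial segment $I$ of the set of scales. It defines two factors
$$\cZ^+(I):=\bigvee_{r\notin I}\cZ(r)\ \subseteq\ \cZ^-(I):=\bigcap_{r\in I}\cZ(r).$$
The maps $v_{ij}$ need not be submersions, so Lemma \ref{l:vn} does not apply to them directly. We get around this by substituting dual functions into each other, a device also used in \cite{PP}.

\begin{prop}[No jumps]\label{p:jump}
Let $I$ be a cut and $f_1,\dots,f_k\in L^\infty(\cZ^-(I))$. Then $\Lambda(f)=\Lambda(\E(f\vert\cZ^+(I)))$.
\end{prop}
\begin{proof}
If $r\in I$ and $2r\notin I$, then the two factors coincide by Lemma \ref{l:fac} (i). So assume that $I$ is closed under doubling. Then $I$ has no supremum, and so it is not internal.

Let $\cB_i$ be the $\sigma$-algebra generated by all the $\cD_i(f)$ with $f_j\in L^\infty(\cZ^-(I))$. It suffices to show that $\cB_i\subseteq\cZ^+(I)$ for all $i$, since we can then replace the $f_i$ one at a time. By (\ref{e:dual}) and Proposition \ref{p:deg},
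\begin{equation}\label{e:Bi}
\cB_i\subseteq\cZ_{s_0}(r)\quad\text{for all }r\in I.
\end{equation}
In particular $\cB_i\subseteq\cZ^-(I)$. For tuples in $L^\infty(\cZ^-(I))$, the value $\Lambda(f)$ is unchanged when $f_j$ is replaced by $\E(f_j\vert\cB_j)$. Testing against $f_i$, we see that the same is true of $\cD_i(f)$.

Let $\mathcal{T}_i^0:=L^\infty(\cB_i)$. Let $\mathcal{T}_i^{m+1}$ be the unital algebra generated by the $\cD_i(f)$ with $f_j\in\mathcal{T}_j^m$. These algebras are closed under conjugation. If each $\mathcal{T}_j^m$ generates $\cB_j$, then every element of $L^\infty(\cB_j)$ is the $L^2$ limit of a bounded sequence in $\mathcal{T}_j^m$. By the previous paragraph, $\mathcal{T}_i^{m+1}$ then generates $\cB_i$. Hence $\mathcal{T}_i^d$ generates $\cB_i$. This algebra is spanned by the constants and by functions
$$\varphi(x)=\int_{Q'}\prod_{l=1}^L\psi_l(x+V_l(t))\,dt.$$
Here $Q'$ is a power of $Q$, each $\psi_l$ is bounded by $1$ and measurable with respect to some $\cB_j$, and each $V_l$ is a sum of $d$ maps $v_{i'j'}$, $i'\neq j'$, in distinct variables. By (\ref{e:null}), each $V_l'$ is surjective almost everywhere.

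Let $\psi$ be the conjugate of $\varphi-\E(\varphi\vert\cZ^+(I))$, and suppose that $\psi\neq0$. Choose $Q''$ as in Lemma \ref{l:vn} with $\vert Q'\setminus Q''\vert\leq\Vert\psi\Vert_2^2/4$. For $r\in I$, write $\Vert\psi\Vert_2^2=\int\psi\varphi$ as an integral of local averages at scale $r$, as at the start of Section \ref{s:deg}. By (\ref{e:Bi}), Lemma \ref{l:vn} applies to almost all the local averages with $\st t\in Q''$. Since $\vert\psi\vert\leq2$, we get
$$\Vert\psi\Vert_{S,r}\geq\Vert\psi\Vert_2^2/(2C)\quad\text{for all }r\in I,$$
with $S$ and $C$ independent of $r$. Since $I$ is not internal, overspill gives a scale $r\notin I$ with $\Vert\psi\Vert_{S,r}>0$. But $\E(\psi\vert\cZ(r))=0$, which contradicts Lemma \ref{l:fac} (iii).
\end{proof}

\section{The martingale over scales}\label{s:mart}

\subsection{Two points of the pattern}
Let $\cM$ be the factor generated by the standard part map $X\to\T^d$. Continuous functions of $\st x$ are constant on infinitesimal cubes, so $\cM\subseteq\cZ(r)$ for every scale $r$. For $i\neq j$, denote $\beta_{ij}(f,g):=\int_\Omega f(x_i)g(x_j)\,du$.

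\begin{lem}\label{l:pair}
We have $\beta_{ij}(f,g)=\beta_{ij}(\E(f\vert\cM),\E(g\vert\cM))$. Moreover, there is a function $\omega$, with $\omega(\theta)\to0$ as $\theta\to0$, which has the following property. If $(\alpha_m)$ and $(\alpha_m')$ are finite families of bounded nonnegative functions with $\sum_m\E(\alpha_m\vert\cM)\leq1$, $\sum_m\E(\alpha_m'\vert\cM)\leq1$ and $\max_m\int\alpha_m\leq\theta$, then $\sum_m\beta_{ij}(\alpha_m,\alpha_m')\leq\omega(\theta)$.
\end{lem}
\begin{proof}
Let $\hat\sigma(\xi):=\int_Qe^{2\pi\mathrm{i}\xi\cdot v_{ij}(t)}\,dt$. By (\ref{e:hyp}) and Proposition \ref{p:equi} with $G=\R$, this is infinitesimal for unlimited $\xi$. Equivalently, it tends to $0$ at infinity. Parseval's identity for lifts therefore gives
$$\beta_{ij}(f,g)=\sum_{\xi\in\Z^d}\hat f(-\xi)\hat g(\xi)\hat\sigma(\xi),$$
where only standard $\xi$ occur. This proves the first assertion. It also shows that for each $\kappa>0$ there is $C_\kappa$ with $\vert\beta_{ij}(f,g)\vert\leq C_\kappa\Vert f\Vert_1\Vert g\Vert_1+\kappa\Vert f\Vert_2\Vert g\Vert_2$. Apply this to $\E(\alpha_m\vert\cM)$ and $\E(\alpha_m'\vert\cM)$. The squares of each of these two families have sum at most $1$, so we may take $\omega(\theta):=\inf_\kappa(C_\kappa\theta+\kappa)$.
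\end{proof}

\begin{prop}[Every local nilfactor is characteristic]\label{p:char}
For all $f_1,\dots,f_k\in L^\infty(X)$ and every scale $r_1$, we have $\Lambda(f)=\Lambda(\E(f\vert\cZ(r_1)))$.
\end{prop}
\begin{proof}
Assume that $\vert f_j\vert\leq1$. Apply the transferred $L^1$-continuity of translations to lifts of the $f_j$. This gives a scale $r_0\leq r_1$ such that almost all the $(f_j)_{x,r_0}$ are essentially constant on limited cubes. So the $f_j$ are $\cZ(r_0)$-measurable. The factors $\cZ(r)$ and $\cZ^\pm(I)$ are totally ordered by inclusion. Define the \emph{energy} of a factor $\cB$ as $\mathcal{E}(\cB):=\sum_j\Vert\E(f_j\vert\cB)\Vert_2^2\leq k$.

Let $\theta>0$. For each multiple $\gamma$ of $\theta$ with $\mathcal{E}(\cZ(r_1))\leq\gamma<\mathcal{E}(\cZ(r_0))$, let $I_\gamma$ be the cut $\{r\colon\mathcal{E}(\cZ(r))>\gamma\}$. Monotone nets of orthogonal projections converge strongly, so
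$$\mathcal{E}(\cZ^+(I_\gamma))\leq\gamma\leq\mathcal{E}(\cZ^-(I_\gamma)).$$
Let $\mathcal{C}_\theta$ be the finite chain consisting of $\cZ(r_1)$, $\cZ(r_0)$ and all the $\cZ^\pm(I_\gamma)$. Suppose that the energies of two consecutive members $\cB\subseteq\cB'$ differ by more than $\theta$. Then some $\gamma$ lies strictly between them, and so $\cZ^+(I_\gamma)\subseteq\cB\subseteq\cB'\subseteq\cZ^-(I_\gamma)$. By Proposition \ref{p:jump}, such a step does not change $\Lambda(\E(f\vert\,\cdot\,))$.

Now let $\theta'$ be a multiple of $\theta$, so that $\mathcal{C}_{\theta'}\subseteq\mathcal{C}_\theta=\{\cB_0\subseteq\cB_1\subseteq\cdots\}$. Group the steps of $\mathcal{C}_\theta$ into blocks $J$, one for each step of $\mathcal{C}_{\theta'}$. There are at most $2k/\theta'+3$ blocks. Discard the blocks with energy increment greater than $\theta'$, and then the steps with increment greater than $\theta$. We have just seen that these contribute nothing. All sums below run over the remaining blocks and steps.

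Write $f^m:=\E(f\vert\cB_m)$ and $d_j^m:=f_j^{m+1}-f_j^m$. By (\ref{e:dual}), $\int d_i^m\,\cD_i(f^m)=0$. So, telescoping twice,
\begin{equation}\label{e:ito}
\Lambda(f^{m+1})-\Lambda(f^m)=\sum_{i<j}\int_\Omega d_i^m(x_i)\,d_j^m(x_j)\,\Phi_{ij}^m\,du,
\end{equation}
where $\Phi_{ij}^m:=\prod_{l<j,\,l\neq i}f_l^m(x_l)\prod_{l>j}f_l^{m+1}(x_l)$. Since $\cM\subseteq\cB_0$, we have
\begin{equation}\label{e:orth}
\E(d_i^m\overline{d_i^{m'}}\vert\cM)=0\quad(m\neq m'),\qquad\sum_m\E(\vert d_i^m\vert^2\vert\cM)\leq1.
\end{equation}

Fix $i<j$. If the block $J$ starts at $\cB_{m(J)}$, denote $\Phi_J:=\prod_{l\neq i,j}f_l^{m(J)}(x_l)$. By (\ref{e:orth}) and Lemma \ref{l:pair},
$$\Bigl\Vert\sum_{m\in J}d_i^m(x_i)d_j^m(x_j)\Bigr\Vert_{L^2(\Omega)}^2=\sum_{m\in J}\beta_{ij}(\vert d_i^m\vert^2,\vert d_j^m\vert^2)\leq\omega(\theta).$$
So if we replace $\Phi_{ij}^m$ by $\Phi_J$ in (\ref{e:ito}), then each block contributes at most $\omega(\theta)^{1/2}$.

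To estimate the cost of this replacement, let $M_J:=\max_{m\in J}\vert\Phi_{ij}^m-\Phi_J\vert$ and $\alpha_{i,J}:=\sum_{m\in J}\vert d_i^m\vert^2$. Doob's maximal inequality, applied to each martingale $f_l^m-f_l^{m(J)}$ on its block, gives $\sum_J\Vert M_J\Vert_2^2\leq4k^2$. By the Cauchy--Schwarz inequality and Lemma \ref{l:pair}, the total cost is at most
$$\sum_J\int_\Omega\alpha_{i,J}(x_i)^{1/2}\alpha_{j,J}(x_j)^{1/2}M_J\,du\leq2k\Bigl(\sum_J\beta_{ij}(\alpha_{i,J},\alpha_{j,J})\Bigr)^{1/2}\leq2k\,\omega(\theta')^{1/2}.$$
Therefore
$$\vert\Lambda(f)-\Lambda(\E(f\vert\cZ(r_1)))\vert\leq k^2\bigl((2k/\theta'+3)\,\omega(\theta)^{1/2}+2k\,\omega(\theta')^{1/2}\bigr).$$
Let $\theta\to0$, and then $\theta'\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{t:gowers}}
Let $v$ be non-degenerate and fix $i$. We may assume that $v_i=0$, and then that all the $f_j$ are supported in a fixed cube. After a fixed dilation of $v$ and of the functions, the integral can be computed on $\T^d$. Let $s_0$ be given by Proposition \ref{p:deg} for the dilated pattern, and let $s:=s_0^\sharp$. If the conclusion fails, then an ultralimit gives $f_j\in L^\infty(X)$ with $\Lambda(f)\neq0$ and $\Vert f_i\Vert_{U^s}=0$.

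The $U^s$ norm is invariant under modulation, and the indicator of a cube is a bounded $L^1$ limit of trigonometric polynomials. Hence $\Vert f_i\Vert_{s,1/m}=0$ for all standard $m\in\N$. By overspill, $\Vert f_i\Vert_{s,r}=0$ for some scale $r$. Theorem \ref{t:gtz} (ii) and Lemma \ref{l:fac} (ii) give $\E(f_i\vert\cZ_{s_0}(r))=0$. Then $\Lambda(f)=0$ by Propositions \ref{p:char} and \ref{p:deg}, a contradiction. We take the largest $s$ over all $i$.

Conversely, suppose that $\sum_jc_je^{\xi\cdot v_j}=0$ with $\xi\neq0$ and $c_i=1$. Let $f_j(x):=\exp(\mathrm{i}R\,\mathrm{Re}(c_je^{\xi\cdot x}))$, and multiply $f_i$ by $1_B$. The integral equals $1$ for every real $R$. Since $\mathrm{Re}\,e^{\xi\cdot x}$ is not a polynomial, its $s$-fold difference is a nonconstant analytic function of $(x,h_1,\dots,h_s)$. So $\Vert f_i\Vert_{U^s}\to0$ as $R\to\infty$, for every $s$. \qed

\section{Proof of the main theorem}\label{s:main}

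\subsection{Convergence for nilsequences}
The absence of obstructions is used only in the following proposition.

\begin{prop}\label{p:conv}
Suppose that $v$ is not obstructed. Let $G/\Gamma$ be a standard nilmanifold, $F$ a standard continuous function on $(G/\Gamma)^k$, and $g\colon\ns\R^d\to\ns G$ a polynomial map. For $w=(y,t)$, denote $h_\lambda(w):=(g(\lambda(y+v_j(t))))_{1\leq j\leq k}$. Then $\int_{B\times Q}F(h_\lambda(w)\Gamma^k)\,dw$ converges as $\lambda\to\infty$ through standard reals.
\end{prop}
\begin{proof}
As at the end of Section \ref{s:equi}, we may assume that $g(0)=1$. Choose an $\R$-linear complement $\mathcal{R}$ to the infinitesimals in $\ns\R$. Apply Lemma \ref{l:split} to the Lie algebra of $\ns\fg$-valued polynomials without constant term, where $\pi$ projects each coefficient to the infinitesimals along $\mathcal{R}$. This gives $g=\ve g'$, where $\log\ve$ has infinitesimal coefficients and $\log g'$ has coefficients in $\mathcal{R}$. For standard $\lambda$ the factor $\ve$ does not affect the integral. So we may assume that $g=g'$.

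Let $H$ be the smallest rational subgroup of $G^k$ such that $h_\lambda(w)\in\ns H$ for all hyperreal $\lambda$ and all $w$. Let $\chi$ be a nontrivial rational character of $H$. Extending $\chi\circ\exp$ to a linear form on $\fg^k$, we get
$$\chi(h_\lambda(w))=\sum_{a\geq1}\lambda^aq_a(w),\qquad q_a(y,t)=\sum_jP_{j,a}(y+v_j(t)),$$
where $P_{j,a}$ is homogeneous of degree $a$ with coefficients in $\mathcal{R}$. By the minimality of $H$, some $q_a$ is nonzero. Expand it in a basis of $\mathcal{R}$ over $\R$. Some component is a nonzero standard function of the same form, and this component is nonconstant because $v$ is not obstructed. So there are standard points $w_\chi,w_\chi'$ with $q_a(w_\chi)-q_a(w_\chi')\in\mathcal{R}\setminus\{0\}$.

Thus $\chi(h_\lambda(w_\chi))-\chi(h_\lambda(w_\chi'))$ is a polynomial in $\lambda$ without constant term, and its largest coefficient is not infinitesimal. Dividing by this coefficient and taking standard parts, we see that for every standard $R$,
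\begin{equation}\label{e:osc}
\vert\chi(h_\lambda(w_\chi))-\chi(h_\lambda(w_\chi'))\vert\geq R
\end{equation}
for all sufficiently large standard $\lambda$.

Suppose that our integral differs from the mean of $F$ on $H/(H\cap\Gamma^k)$ by more than a standard $\e>0$ for arbitrarily large standard $\lambda$. By countable saturation, there is a hyperreal $\lambda$ for which the internal integral has this property and (\ref{e:osc}) holds for all $\chi$ and all standard $R$. This contradicts Proposition \ref{p:equi} for the tame algebra $\cA$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
\textbf{Step 1: obstructed patterns are avoidable.}
This step does not use non-degeneracy. By homogeneity, (\ref{e:obs}) gives $\sum_jP_j(x+\lambda v_j(t))=\lambda^a$. Let $E$ be the set of $x$ for which every $P_j(x)$ is within $1/(4k)$ of an integer. Then $E$ contains no copy of size $\lambda$ when $\lambda^a\in\frac12+\Z$. Let $R_1,\dots,R_m$ be a basis of the additive group generated by the $P_j$. By Proposition \ref{p:equi}, the map $(R_1,\dots,R_m)$ on $[0,N]^d$ becomes equidistributed in $\T^m$ as $N\to\infty$. Hence $\delta^*(E)>0$.

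\textbf{Step 2: reduction to a local nilfactor.}
Suppose that $v$ is not obstructed and $\delta^*(E)\geq\delta$. Take an ultralimit of growing cubes on which the density of $E$ tends to $\delta^*(E)$, and rescale it to $X$. This turns $1_E$ into $f\colon X\to\{0,1\}$ with $\int f\geq\delta$, and turns the unit of length into a scale $r$. For standard $\lambda>0$, denote
$$\Lambda^\lambda(f_1,\dots,f_k):=\int_\Omega\prod_jf_j(x+\lambda rv_j(t))\,du,\qquad\Lambda^\lambda(f):=\Lambda^\lambda(f,\dots,f).$$
The copies which wrap around the torus form a null set. So the left side of (\ref{e:count}) is at least $\Lambda^\lambda(f)$. We claim that $\Lambda^\lambda(f)$ converges as $\lambda\to\infty$.

Let $I$ be the cut $\{\rho\colon\rho=O(r)\}$, and let $f':=f-\E(f\vert\cZ^+(I))$. By Lemma \ref{l:fac} (iii), $\Vert f'\Vert_{s,\lambda r}=0$ for all unlimited $\lambda\leq r^{-1/2}$. By overspill, $\Vert f'\Vert_{s,\lambda r}\to0$ as $\lambda\to\infty$ through standard reals. On the other hand,
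$$\Lambda^\lambda(f_1,\dots,f_k)=\int_X\Bigl(\int_B\int_Q\prod_j(f_j)_{x,\lambda r}(z+v_{ij}(t))\,dt\,dz\Bigr)dx.$$
Apply Theorem \ref{t:gowers} to the inner integral. For functions bounded by $1$ and every $\e>0$, we get $\vert\Lambda^\lambda(f_1,\dots,f_k)\vert\leq\e+\Vert f_i\Vert_{s,\lambda r}/\eta(\e)$. So in proving the claim we may replace $f$ by $\E(f\vert\cZ^+(I))$. Since $\Lambda^\lambda$ is $L^1$-continuous uniformly in $\lambda$, we may further assume that $f$ is $\cZ(\rho)$-measurable for some scale $\rho\notin I$.

\textbf{Step 3: convergence.}
Let $\kappa:=r/\rho\approx0$, and fix a sequence of standard $\lambda\to\infty$. We have $\Lambda^\lambda(f)=\int_X\Theta_\lambda(f_{x,\rho})\,dx$, where
$$\Theta_\lambda(\phi):=\int_B\int_{B\times Q}\prod_j\phi\bigl(z+\kappa\lambda(y+v_j(t))\bigr)\,dy\,dt\,dz.$$
Suppose that $\phi=F(z,g(z)\Gamma)$ is a nilsequence. For fixed $z$, the first argument of $F$ may be replaced by $\st z$. So the inner integral converges by Proposition \ref{p:conv}, applied to $g(z+\kappa\,\cdot)$. By dominated convergence, $\Theta_\lambda(\phi)$ converges. By $L^1$ approximation, $\Theta_\lambda(f_{x,\rho})$ converges for almost every $x$. Dominated convergence now proves the claim.

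\textbf{Step 4: positivity.}
We return to the original $f$. By the theorem of Furstenberg and Katznelson \cite{FK}, there is $N_0=N_0(\delta,k)$ such that every subset of $\{1,\dots,N_0\}^k$ of density at least $\delta/2$ contains $b,b+me_1,\dots,b+me_k$ for some $b$ and some $1\leq m\leq N_0$. Here $e_j$ is the $j$-th unit vector. For $(x,t)\in\Omega$, consider the set of $b$ with $f(x+\lambda r\sum_jb_jv_j(t))=1$. Its mean density is at least $\delta$, so its density is at least $\delta/2$ on a subset of $\Omega$ of measure at least $\delta/2$. Summing over $b$ and $m$ and using translation invariance, we get
$$N_0^k\sum_{m=1}^{N_0}\Lambda^{m\lambda}(f)\geq\delta/2\quad\text{for every }\lambda>0.$$
Hence $\lim_{\lambda\to\infty}\Lambda^\lambda(f)\geq\delta/(2N_0^{k+1})$. This proves (\ref{e:count}) with $c:=\delta/(4N_0^{k+1})$, and so $v$ is unavoidable. \qed

\subsection{Proofs of the corollaries}

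\begin{lem}\label{l:alg}
An algebraic pattern satisfying (\ref{e:hyp}) is non-degenerate.
\end{lem}
\begin{proof}
This is the classical argument of Liouville. Fix $\xi\neq0$. Applying (\ref{e:hyp}) to its real or imaginary part, we see that each $\xi\cdot v_{ij}$, $i\neq j$, is nonconstant. On a generic segment in $Q$, the $u_j:=\xi\cdot v_j$ are algebraic functions of one variable with nonconstant differences. Suppose that there is a relation $\sum_jc_je^{u_j}=0$, and take a shortest one with nonzero algebraic coefficients. Divide by one term and differentiate. By minimality, the ratio of any two terms is constant. So some $e^{u_j-u_i}$ with $i\neq j$ is algebraic. This is impossible, because $u_j-u_i$ has a pole on its compact Riemann surface.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:alg}]
The first assertion follows from Lemma \ref{l:alg} and Theorem \ref{t:main}. Let $d=1$. Deleting repeated maps $v_j$ changes neither property, and a single point is unavoidable and not obstructed. After the deletions, (\ref{e:hyp}) can fail only if some $v_{ij}$ is a nonzero constant. Then $v$ is obstructed in degree $1$, and so it is avoidable by Step 1.
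\end{proof}

\begin{proof}[Proof of Corollary \ref{c:sym}]
Suppose that (\ref{e:obs}) holds. Its part of degree $a$ in $x$ gives $\sum_jP_j=0$. If $\sigma$ is the common distribution, then integrating (\ref{e:obs}) gives $1=\int\sum_jP_j(x+y)\,d\sigma(y)=0$. So $v$ is not obstructed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:ap}]
Corollary \ref{c:alg} applies. Suppose that a homogeneous $P$ of degree $1\leq a\leq k-1$ equals $1$ on $\Sigma$. Then the identity $\sum_{j=0}^a(-1)^{a-j}\binom ajP(x+ju)=a!P(u)$ gives an obstruction.

Conversely, suppose that $\sum_{j=0}^{k-1}P_j(x+ju)=1$ for $u\in\Sigma$, with each $P_j$ homogeneous of degree $a$. Then $P:=\sum_jj^aP_j$ equals $1$ on $\Sigma$, so we may assume that $a\geq k$. Choose $\vert\alpha\vert=a-k+1$ such that the $R_j:=\partial^\alpha P_j$ are not all zero. The polynomial $\sum_jR_j(x+ju)$ vanishes for $u\in\Sigma$. It is not identically zero: otherwise, setting $u=\theta x$ gives $\sum_j(1+j\theta)^{k-1}R_j=0$, and the $k$ polynomials $(1+j\theta)^{k-1}$ are linearly independent.

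The ideal of $\Sigma$ is prime of height one, so it has a generator $F$, and we have just shown that $\deg F\leq k-1$. Since $F$ divides $P-1$, we may normalize $F(0)=1$. For $u\in\Sigma$, the polynomial $\theta\mapsto F(\theta u)$ divides $\theta^a-1$, which leaves finitely many possibilities. By connectedness, every homogeneous component of $F$ is constant on $\Sigma$. These constants sum to $0$, so some component of positive degree is a nonzero constant on $\Sigma$.
\end{proof}

\section{Open questions}\label{s:open}

By Theorem \ref{t:gowers}, degenerate patterns cannot be treated with Gowers norms alone. The criterion of Theorem \ref{t:main} still makes sense for them.

\begin{ques}
Is every pattern which is not obstructed unavoidable?
\end{ques}

The argument of Section \ref{s:mart} has no counterpart over a prime field, where there are no small scales on which a variety is nearly flat.

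\begin{ques}
Does Theorem \ref{t:gowers} hold over $\mathbb{F}_p^d$, as $p\to\infty$, for patterns parametrized by a geometrically irreducible variety and satisfying (\ref{e:hyp})?
\end{ques}

\begin{ques}
What is the smallest $s$ in Theorem \ref{t:gowers}? Can $\eta$ be taken to be a power of $\delta$?
\end{ques}

\appendix

\section{The inverse theorem on a cube}\label{s:app}

We recall the discrete results in their limit form. Let $N$ be an unlimited integer, and let $b$ be a bounded internal function on $\{0,\dots,N-1\}^d$. A \emph{discrete nilsequence of degree $D$} is a function $F(g(m)\Gamma)$, where $G/\Gamma$ is a standard nilmanifold with a rational filtration of degree $D$, the function $F$ is standard and Lipschitz, and $g$ is an internal polynomial sequence adapted to the filtration. Gowers norms are normalized by the size of the box.
\begin{enumerate}[(a)]
\item If $D\geq1$ and $\Vert b\Vert_{U^{D+1}}\not\approx0$, then $b$ correlates with a discrete nilsequence of degree $D$.
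\item If $b$ correlates with a discrete nilsequence of degree $D$, then $\Vert b\Vert_{U^{D+1}}\not\approx0$.
\end{enumerate}
For $d=1$, statement (a) is the main theorem of \cite{GTZ}. The general case follows through the Freiman isomorphism $m\mapsto\sum_im_i(10N)^{i-1}$, whose image has positive density in an interval. Statement (b) is the elementary converse \cite[Appendix G]{GTZ4}. It is proved in any dimension by splitting $F$ into vertical characters and inducting on $D$, since differencing lowers the degree of such a nilsequence \cite[Appendix E]{GTZ}.

\begin{proof}[Proof of Theorem \ref{t:gtz}]
By transfer, $a$ has an internally continuous lift which vanishes on the boundary of the cube. Choose $N$ so large that $b(m):=a(m/N)$ satisfies $a(z)\approx b(\lfloor Nz\rfloor)$ everywhere, and that the Riemann sums for the Gowers norms of $a$ are correct up to infinitesimals.

For Part (ii), suppose that $a$ correlates with $F(z,g(z)\Gamma)$, of order at most $s$. By uniform approximation, we may take $F(z,y)=e^{\mathrm{i}\xi\cdot z}F_1(y)$ with $F_1$ Lipschitz. The map $g$ is adapted to the filtration $\exp\fg^{(\lceil i/s\rceil)}$, $i\geq1$, of degree at most $s^2$. Write $z=(m+y)/N$ and fix a suitable $y\in\ns B$. Then $b$ correlates with a discrete nilsequence of degree $s^2$. By (b), we may take $s^\sharp:=s^2+1$.

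For Part (i), suppose that $\Vert a\Vert_{U^s}>0$, where we may assume that $s\geq2$. By (a), $a$ correlates with some $F(g(\lfloor Nz\rfloor)\Gamma)$. It also correlates with $\psi(\{Nz\})F(g(\lfloor Nz\rfloor)\Gamma)$, if $\psi\in C_c((0,1)^d)$ is close enough to $1$ in $L^1$. We show that this last function is a nilsequence, by the usual suspension.

Let $G_1$ be the nilpotent Lie group of adapted polynomial maps $\R^d\to G$, and let $\Gamma_1$ be the lattice of those which send $\Z^d$ into $\Gamma$. Let $\tilde G:=G_1\rtimes\R^d$ and $\tilde\Gamma:=\Gamma_1\rtimes\Z^d$, where $S^xpS^{-x}=p(\cdot+x)$ for $x\in\R^d$ and $p\in G_1$. Then $\tilde G$ is nilpotent. The formula
$$\tilde F(S^yp\tilde\Gamma):=\psi(y)F(p(0)\Gamma),\qquad y\in[0,1)^d,\ p\in G_1,$$
defines a standard continuous function on $\tilde G/\tilde\Gamma$. The sequence $g$ extends to an element of $\ns G_1$, and our function is $\tilde F(S^{Nz}g\tilde\Gamma)$.
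\end{proof}

\end{document}
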